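\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\sfr}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
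\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}

\title{Height-free isogeny estimates for arbitrary monodromy.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\abstractname}{Abstract.}
\begin{abstract}
We extend Alp\"oge's height-free isogeny estimate beyond abelian varieties of $\GL_2$-type.

Precisely, any two $K$-isogenous $g$-dimensional abelian varieties $A,B$ over a number field $K$ are linked by a $K$-isogeny of degree at most $(2|\Delta_K|\,N\,\delta(A)\,\delta(B))^{\kappa}$. Here $N$ is the product of the bad residue characteristics, $\kappa$ is computable from $g$ and $[K:\Q]$, and $\delta$ is the discriminant of a lattice in the monodromy Lie algebra. The invariant $\delta$ equals $1$ in the $\GL_2$-type case and is constant on the Galois generic points of a Shimura variety of Hodge type.

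Over $\Q$, modularity theorems let us give an effective bound free of $\delta$ whenever the simple factors have dimension at most $3$. In particular we effectively bound the number of abelian surfaces and threefolds over $\Q$ with given bad primes.
\end{abstract}

\tableofcontents

\section{Introduction.}

Faltings' theorem \cite{Fal} that isogeny classes over number fields are finite has been made quantitative by Raynaud \cite{Ray85}, Masser--W\"ustholz \cite{MW}, and Gaudron--R\'emond \cite{GR}, among others. The resulting bounds on the size of a class involve the Faltings height of a member, and in general no effective bound for that height is known. Alp\"oge \cite[Theorem 1.1]{Alp} showed that for abelian varieties of $\GL_2$-type the height can be dispensed with: $\Hom_K(A,B)$ is generated by isogenies whose degrees are effectively bounded by the dimension, the field, and the bad primes.

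Our aim is to drop the hypothesis on endomorphisms. Theorem \ref{main} applies to all abelian varieties. It replaces the height by the discriminant of a certain lattice, and its bound is polynomial. Theorem \ref{overQ} removes the discriminant too, over $\Q$ and in low dimension. Corollary \ref{count} records the resulting counts. Everything rests on Theorem \ref{parabolic}, an irreducibility statement which holds for every abelian variety and involves neither height nor discriminant.

\subsection{Main theorems.}

For a finite set $S$ of places of a number field $K$, let $\Delta_{K,S}$ be $2|\Delta_K|$ times the product of the rational primes lying below $S$.

Let $A/K$ be an abelian variety. Write $\Gamma_p\subseteq \GL(T_pA)$ for the image of Galois and $G_p$ for its Zariski closure. Let $\sfr_p$ be the sum of the simple ideals of $\Lie G_p$ which are \emph{not} of Dynkin type $\mathsf{A}$. Put $L_p:=\sfr_p\cap\End(T_pA)$ and
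$$\delta(A):=\prod_p\,[L_p^\vee:L_p],$$
the dual being taken in $\sfr_p$ for the form $\tr(XY)$. This number is unchanged by finite extension of $K$. It is finite by Wintenberger's theorem on reductive models (see \cite[Theorem 1.1(c)]{Zyw}). Finally let $\disc(A)$ be the absolute value of the discriminant of $\End_K(A)$ for the same form.

\begin{thm}\label{main}
Fix $g,d\in\Z^+$. Then: one can compute $\kappa=\kappa(g,d)$ with the following property.
\begin{itemize}
\item Let $[K:\Q]=d$, and let $A,B/K$ be $K$-isogenous abelian varieties of dimension $g$ with good reduction outside $S$. Then: $K$-isogenies of degree at most
$$\big(\Delta_{K,S}\cdot\delta(A)\cdot\delta(B)\big)^{\kappa}$$
generate the group $\Hom_K(A,B)$. The same quantity bounds $\disc(A\times B)$.
\end{itemize}
\end{thm}

If $A$ is of $\GL_2$-type over $\Qbar$ then all $\sfr_p$ vanish and $\delta(A)=\delta(B)=1$. So Theorem \ref{main} contains Alp\"oge's theorem, and makes its constant polynomial in $\Delta_{K,S}$.

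More generally, take a Shimura variety of Hodge type with group $\mathbf{G}\subseteq\GSp(H\otimes\Q)$, where $H$ is a lattice, and with neat level preserving $H\otimes\widehat{\Z}$. Call a point $x$ \emph{Galois generic} if $G_p\supseteq\mathbf{G}^{\mathrm{der}}_{\Q_p}$ for all $p$. For such points $\delta(A_x)$ depends only on $(H,\mathbf{G})$, whatever the Dynkin type and the symplectic embedding.

\begin{thm}\label{overQ}
Fix $g\in\Z^+$ and a finite set $S$ of primes. Then: one can compute $C_{g,S}$ with the following property.
\begin{itemize}
\item Let $A,B/\Q$ be $\Q$-isogenous abelian varieties of dimension $g$ with good reduction outside $S$, whose $\Q$-simple factors have dimension at most $3$. Then: $\Q$-isogenies of degree at most $C_{g,S}$ generate $\Hom_\Q(A,B)$.
\end{itemize}
\end{thm}

Nothing is assumed here about endomorphisms or polarizations.

\begin{cor}\label{count}
Among the $g$-dimensional abelian varieties $A/K$ with good reduction outside $S$, the number of $K$-isomorphism classes of each of the following kinds is effectively bounded in terms of $g$, $K$, $S$, and $D$:
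\begin{enumerate}
\item those with $\delta(A)\le D$ (for example, those attached to the Galois generic points of a given Shimura variety of Hodge type);
\item if $g\le3$, those with a polarization of degree at most $D$;
\item if $g\le 3$ and $K=\Q$, all of them.
\end{enumerate}
\end{cor}

By a \emph{model} we mean a reductive group scheme over $\OO:=\overline{\Z}_p$ with generic fibre $G_p^\circ\otimes\Qbar_p$.

\begin{thm}\label{parabolic}
Fix $g,d\in\Z^+$. Then: one can compute $\kappa=\kappa(g,d)$ such that, for each $g$-dimensional $A/K$ with $[K:\Q]=d$ and good reduction outside $S$, there is a positive integer $M\le\Delta_{K,S}^\kappa$ with the following property.
\begin{itemize}
\item Let $p$ be a prime, $m\in\Q^+$, and $\GG$ a model with $\Gamma_p\cap G_p^\circ\subseteq\GG(\OO)$. Suppose that this group reduces modulo $p^m$ into a proper parabolic subgroup of $\GG$. Then: $m\le v_p(M)$.
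\end{itemize}
\end{thm}

\subsection{Technique.}

A parabolic subgroup modulo $p^m$ gives a Galois character $\chi$ whose Frobenius values are congruent to Weil numbers. Integral Hodge--Tate theory shows that $\chi$ is approximately algebraic on inertia. By pigeonhole we find two small primes whose quotient has a small generator, and reciprocity at that generator gives a congruence between numbers of small height. Faltings' Lemma lets us arrange that the congruence is not an equality. This proves Theorem \ref{parabolic}. Fundamental units do not appear, which is why the bound is polynomial in $|\Delta_K|$.

It follows that any two models containing the Galois image are close. We then show that $T_pA$ is nearly stable under the root vectors of such a model. In type $\mathsf{A}$ this is automatic, and in the other types the loss is at most $\delta(A)$. So $T_pA$ and $T_pB$ are nearly modules over the same maximal order, and Minkowski's theorems produce the isogenies.

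For Theorem \ref{overQ}, what remains is a splitting of a symplectic representation of dimension $4$ or $6$ modulo $p^m$. One summand has rank two and is odd, and we compare it with modular forms.

\subsection{Remarks.}

Our outline follows \cite{Alp}: lift a residual character, compare Frobenius values at a Faltings--Serre set, and control the algebra spanned by Galois. The study of such characters goes back to Serre \cite{Ser72}. For arbitrary abelian varieties and large $p$ it was carried out by Larson--Vaintrob \cite{LV}. Frobenius tori are due to Serre \cite{SerIV}, and we use integral models in the manner of Larsen \cite{Lar}. Zywina \cite{Zyw} combines a generic Frobenius with Masser--W\"ustholz to get large image results which depend on the height.

The use of Serre's modularity conjecture against two-dimensional constituents is due to Dieulefait \cite{Die}. In this way Banwait et al.\ \cite{BBK} bound, under GRH, the nonsurjective primes of a genus $2$ Jacobian over $\Q$ with no extra endomorphisms in terms of its conductor. The terminating search in Section \ref{smallprimes} is a global version of a local device in \cite[\S5.2]{Alp}.

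Theorem \ref{overQ} and Corollary \ref{count}(3) use the Fontaine--Mazur conjecture for $\GL_2/\Q$ (Theorem \ref{modularity}). Its last cases at $p=3$ and $p=2$ are proved in the preprints \cite{Zha} and \cite{OAI}. We need those two preprints only to bound the $3$-part and the $2$-part of $\disc(A\times B)$. Our other results use no modularity.

One would like Theorem \ref{main} without $\delta$ for all abelian varieties, and we do not prove this. Outside type $\mathsf{A}$ there are proper semisimple subgroups of full rank, such as $\Sp_4\times\Sp_4\subseteq\Sp_8$. They lie in no proper parabolic subgroup and impose no identity on characteristic polynomials, so our method does not detect them.

\section{Results from the literature.}

\subsection{Conventions.}

Throughout, $A/K$ has dimension $g$ and good reduction outside $S$, $d=[K:\Q]$, and $\Delta=\Delta_{K,S}$. Implied constants are effectively computable and depend only on $g$ and $d$, never on $p$. A quantity is \emph{bounded} if it is $O(1)$ and \emph{small} if it is at most $\Delta^{O(1)}$. Heights of algebraic numbers are multiplicative.

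An extension of $K$ is \emph{admissible} if it has bounded degree and is unramified outside the primes dividing a small integer. Its discriminant is then small, so passing to it does not change the meaning of these words.

Fix embeddings $\Qbar\subseteq\Qbar_p$ and normalize $v=v_p$ by $v(p)=1$. For rational $m$, $p^m$ denotes any element of valuation $m$. Frobenius elements are arithmetic. When $p$ is understood we write $\Gamma=\Gamma_p$, $V=V_pA\otimes\Qbar_p$, and $G=G_p^\circ\otimes\Qbar_p$.

\subsection{Monodromy groups.}

\begin{thm}\label{monodromy}\leavevmode
\begin{enumerate}
\item (Faltings \cite{Fal}.) $V_pA$ is semisimple, and the commutant of $\Gamma_p$ in $\End(T_pA)$ is $\End_K(A)\otimes\Z_p$.
\item (Serre \cite{SerIV}; see \cite[\S2]{Zyw}.) The rank of $G_p^\circ$ is independent of $p$. So is the least extension $K^{\mathrm{conn}}/K$ over which $G_p$ becomes connected, and this extension is admissible.
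\item (Pink \cite[Corollary 5.11]{Pin}.) The irreducible $G$-constituents of $V$ are minuscule. That is, the weights of each form one Weyl orbit, have multiplicity one, and pair with every coroot to $0$ or $\pm1$.
\item (See \cite[\S2.4]{Zyw}.) There is a bounded $c_0$ such that, at each good prime, the multiplicative relations among the $2g$ Frobenius eigenvalues are generated by those with exponents in $[-c_0,c_0]$.
\end{enumerate}
\end{thm}

Call $K$ \emph{prepared} if it is Galois over $\Q$ and totally imaginary, $A/K$ is semistable, and the $G_p$ are connected. The Galois closure of $K^{\mathrm{conn}}(A[15],\sqrt{-1})$ is admissible and prepared.

Suppose $K$ is prepared. Let $\TT\subseteq G$ be a maximal torus, $W$ the Weyl group, and $\omega_1,\dots,\omega_{2g}$ the weights of $V$. Let $\NN_p$ be the set of sums of at most $2g$ weights which are \emph{not} $W$-invariant. For $\gamma\in G$, let $\NN_p(\gamma)$ be the set of their values at a conjugate in $\TT$ of the semisimple part of $\gamma$.

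A good prime $\qq$ is \emph{generic} if its Frobenius eigenvalues generate a free abelian group whose rank is that of $G$. In that case, for every $p\nmid\Nm\qq$, the semisimple element $\Frob_\qq$ generates a Zariski dense subgroup of a maximal torus of $G_p$.

A $W$-invariant element of $\Z[X^*(\TT)]$ is a virtual character of $G$. Taking $p=2$, define in this way
$$F_{\mathrm{gen}}:=\prod_\xi(\xi-1),$$
where $\xi$ runs over the nontrivial characters $\sum e_i\omega_i$ with $|e_i|\le c_0$.

\begin{lem}\label{generic}
Let $K$ be prepared and let $\qq\nmid\Delta$ satisfy $F_{\mathrm{gen}}(\Frob_\qq)\ne0$. Then: $\qq$ is generic, and $\NN_p(\Frob_\qq)\subseteq\Qbar$ is the same set for all $p\nmid\Nm\qq$.
\end{lem}

\begin{proof}
By Theorem \ref{monodromy}(4), every relation among the eigenvalues holds among the weights. So $\qq$ is generic, and for each $p\nmid \Nm\qq$ evaluation at $\Frob_\qq$ identifies $X^*(\TT)$ with the group generated by the eigenvalues.

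The $W$-invariant characters are those in the $\Q$-span of the determinants of the isotypic components of $V$. These components are cut out by the primitive central idempotents $e$ of $\End_K(A)\otimes\Qbar$. The numbers $\tr(e\Frob_\qq^k)$ are $\Qbar$-linear combinations of traces of endomorphisms of the reduction of $A$, so they are independent of $p$. Hence so are the determinants of $\Frob_\qq$ on the components.
\end{proof}

\subsection{Chebotarev and Faltings' Lemma.}

Write $\pi_C(X)$ for the number of primes of norm at most $X$ with Frobenius class $C$.

\begin{thm}[Thorner--Zaman, Stark]\label{chebotarev}
Let $L/K$ be an admissible Galois extension or the Hilbert class field. Then: there is a bounded $c$ such that $\pi_C(X)\ge X/(\Delta^c\log X)$ for all $C$ and all $X\ge\Delta^c$. In the admissible case $\Gal(L/K)$ has a subgroup of index at most $2$ on each coset of which $\pi_C(X)/|C|$ varies by a factor of at most $3/2$.
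\end{thm}

Indeed \cite[Theorems 1.1 and 1.4]{TZ} give the main term $\frac{|C|}{[L:K]}(\mathrm{Li}(X)-\theta_1\mathrm{Li}(X^{\beta_1}))$, with relative error as small as we like in such a range. By \cite{Sta}, an exceptional zero satisfies $1-\beta_1\ge\Delta^{-O(1)}$, and $\theta_1$ is the value at $C$ of a character of order at most $2$.

\begin{lem}[Faltings]\label{faltings}
Let $\rho$ be a representation of $\Gal(\Qbar/K)$ of bounded dimension over an extension $E/\Q_2$ of bounded degree, unramified outside $\Delta$. Let $F\neq0$ be a class function which is an $E$-linear form in $\rho$. Then: there are an admissible Galois extension and a conjugacy class of its group on whose preimage $F$ never vanishes.
\end{lem}

\begin{proof}
Let $R$ be the $\oo_E$-span of the image and $\varpi$ a uniformizer. Scale $F$ so that $F(R)=\oo_E$. Then $F\bmod\varpi$ is not identically zero on the Galois group, and it factors through $(R/\varpi R)^\times$, which has bounded order.
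\end{proof}

The lemma applies to $F_{\mathrm{gen}}$, and to any virtual character whose weights are bounded integer combinations of the $\omega_i$, because $G_2$ splits over an extension of bounded degree.

\subsection{Semistable abelian varieties over $p$-adic fields.}\label{local facts}

Let $A'$ be semistable over a finite extension $L/\Q_p$ of ramification index $e$. By \cite[IX]{SGA7}, $T_pA'$ has a saturated submodule $T^f$ which is the Tate module of a $p$-divisible group over $\oo_L$, with unramified quotient. For the Tate module $T$ of any $p$-divisible group over $\oo_L$, the Hodge--Tate complex
\begin{equation}\label{HT}
0\to\oo_{\Cp}(1)^a\to T\otimes\oo_{\Cp}\to\oo_{\Cp}^b\to0
\end{equation}
is equivariant and has cohomology killed by $p^2$ \cite[Th\'eor\`eme II.1.1]{Far}.

Say that a tame character has \emph{amplitude} at most $a$ if it is a product of the fundamental characters of some level with exponents in $[-a,a]$. By Raynaud \cite[Corollaire 3.4.4]{Ray74}, the characters of inertia occurring in $A'[p]\otimes\overline{\mathbb{F}}_p$ have amplitude at most $e$. If $a<p-1$, expansion in base $p$ shows that such a product is trivial only when all its exponents vanish.

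\subsection{Models.}

\begin{lem}\label{models}\leavevmode
\begin{enumerate}
\item Let $\GG$ be a model and $E/\Q_p$ a finite extension. Every compact subgroup of $G_p^\circ(E)$ lies in $h\GG(\OO)h^{-1}$ for some $h\in G(\Qbar_p)$.
\item Write $h\in\GG(\OO)\,t\,\GG(\OO)$, with $t$ an antidominant element of a split maximal torus of $\GG$. Let $\alpha$ be a simple root with $m:=-v(\alpha(t))>0$. Then: $\GG(\OO)\cap h\GG(\OO)h^{-1}$ reduces modulo $p^m$ into a proper parabolic subgroup of $\GG$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part is \cite[Theorem 4.8]{BHKT}; see also \cite[Lemma 2.4]{Lar}. For the second we may take $h=t$. The maximal parabolic attached to $\alpha$ is the stabilizer of the highest weight line in a Weyl module whose highest weight $\lambda$ is a multiple of the corresponding fundamental weight. Every other weight $\mu$ has $\lambda-\mu\ge\alpha$. So if $\gamma$ and $t^{-1}\gamma t$ are both integral, then $\gamma$ preserves this line modulo $p^m$.
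\end{proof}

\section{A priori control of characters modulo $p^m$.}

\begin{lem}\label{local}
Let $E/\Q_p$ be Galois of bounded degree, $L\subseteq E$ a subfield, and $A'/L$ a semistable abelian variety of any dimension. Let $r$ be bounded and $0<m\in v(E^\times)$. Let $\chi$ be a character of $\Gal(\Qbar_p/L)$ such that $(\oo_E/p^m)(\chi)$ is a quotient of $(T_pA')^{\otimes r}\otimes\oo_E$. Then: there are a bounded $c\in\Z^+$ and bounded integers $k_\tau,k'_\tau$, indexed by the embeddings $\tau:L\to E$, such that
\begin{enumerate}
\item $\chi(\rec u)\equiv\prod_\tau\tau(u)^{k_\tau}$ modulo the maximal ideal, for all $u\in\oo_L^\times$;
\item if $m\ge c$, then $\chi(\rec u)\equiv\prod_\tau\tau(u)^{k'_\tau}\pmod{p^{m/c}}$ for all $u\in1+p^c\oo_L$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On inertia the residual character has amplitude at most $re$. If $p-1>2re$, its exponents are unique, hence invariant under the Frobenius of $L$. So it is a product, with bounded exponents, of fundamental characters of level the residue degree of $L$. These correspond to the characters $u\mapsto\tau(u)^{-1}$. If $p-1\le2re$, the residue field of $L$ has bounded size and there is nothing to prove.

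(2) We may assume that $m$ exceeds any given bounded number. For a suitable bounded $a$, the homomorphism $p^a\log\chi$ takes values in $\oo_E/p^m$ and kills the torsion of the abelianized Galois group. It therefore lifts to a continuous homomorphism $f:\Gal(\Qbar_p/L)\to\oo_E$. Write
$$f(\rec u)=p^a\sum_\tau s_\tau\,\tau(\log u)\qquad(u\in\oo_L^\times),$$
with $s_\tau\in E$. It suffices to show that each $s_\tau$ is congruent to a bounded integer modulo $p^{m'}$, for some $m'\gg m$. Indeed, for $c$ large both sides of (2) are $1$ modulo $p^2$, and there the logarithm is an isometry. The hypothesis is stable under applying $\Gal(E/\Q_p)$ to the values of $\chi$. So we need only treat $s:=s_\tau$ for $\tau$ the inclusion.

Restrict to $H:=\Gal(\Qbar_p/E)$. Unramified homomorphisms $H\to E$ are coboundaries in $\Cp$. So are the logarithms of the conjugates of a Lubin--Tate character of $E$ by nontrivial automorphisms \cite[III, Appendix]{Ser68}. As $\cyc(\rec u)=\Nm(u)^{-1}$ on units, it follows that
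\begin{equation}\label{cobound}
f+p^as\log\cyc\quad\text{is a coboundary on $H$ with values in $\Cp$.}
\end{equation}

By \eqref{HT}, $U:=(T_pA')^{\otimes r}\otimes\oo_{\Cp}$ has a stable filtration of length at most $4^r$ with free graded pieces. Each piece contains some $\oo_{\Cp}(k)^n$, with $0\le k\le r$, with cokernel killed by $p^{2r}$. We have a linear surjection $\varphi:U\to\oo_{\Cp}/p^m$ with $\varphi(\sigma u)=\chi(\sigma)\sigma(\varphi(u))$ for $\sigma\in H$.

If $\varphi$ is divisible by $p^{m/2}$ on the first step of the filtration, pass to the quotient by that step and halve $m$. Since $\varphi$ is surjective, this process stops at some $m_1\gg m$. There we find $u$ with $\sigma u=\cyc(\sigma)^ku$ such that $x:=\varphi(u)$ has $v(x)<m_1/2+2r$. Thus
$$\chi(\sigma)\cyc(\sigma)^{-k}\equiv x/\sigma(x)\pmod{p^{m_2}},\qquad m_2:=m_1/2-2r\gg m.$$
Take logarithms and use \eqref{cobound}. We obtain $y\in\Qbar_p$ with
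$$p^a(s+k)\log\cyc(\sigma)\equiv\sigma y-y\pmod{p^{m_2}}\qquad(\sigma\in H).$$

The left side vanishes when $\sigma$ fixes $E(\mu_{p^\infty})$. By Ax's lemma \cite{Ax} we may therefore take $y\in E(\zeta)$, with $\zeta\in\mu_{p^\infty}$, at the cost of lowering $m_2$ by $2$. Now apply the normalized trace $E(\zeta)\to E$, which kills $\sigma y-y$. This map lowers valuations by $O(1)$: the different of $E/\Q_p$ multiplies $\oo_{E(\zeta)}$ into $\oo_E[\zeta]$, and the normalized trace of a power of $\zeta$ lies in $\frac12\oo_E$. Since $v(\log\cyc(\sigma))$ is bounded for some $\sigma\in H$, we get $v(s+k)\ge m_2-O(1)$.
\end{proof}

\section{A priori control of Frobenius elements.}

In this section $K$ is prepared. For $\theta=\sum n_\sigma\sigma\in\Z[\Gal(K/\Q)]$ write $x^\theta=\prod\sigma(x)^{n_\sigma}$, and likewise for ideals.

\subsection{A pair of test primes.}

\begin{lem}\label{pair}
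Let $\theta$ have bounded coefficients and let $n\in\Z^+$ be small. Then: there are primes $\qq,\qq'\nmid n\Delta$ of small norm, and $x\in K^\times$ of small height, such that $(x)=\qq/\qq'$, $x\equiv1\pmod n$, and
$$x^\theta w'\ne w$$
whenever $p\nmid\Nm\qq$, $w\in\NN_p(\Frob_\qq)$, and $w'$ is a product of Frobenius eigenvalues at $\qq'$.
\end{lem}

\begin{proof}
Call $\qq\nmid\Delta$ \emph{useful} if $(w)\ne\qq^\theta$, as fractional ideals of $\overline\Z$, for all such $p$ and $w$. We claim that for some bounded $c$ and all $X\ge\Delta^c$ there are at least $X/(\Delta^c\log X)$ useful primes of norm at most $X$.

Let $\ell$ be a bounded integer killing every root of unity of degree at most $d\cdot(2g)!$. Let $J$ be the group of fractional ideals $\af$ of $K$ such that $\af^{\ell\theta}=(a)$ for some $a\in K^\times$ whose archimedean absolute values are all equal. Suppose $(w)=\qq^\theta$. For $\sigma\in\Gal(\Qbar/K)$, the unit $\sigma(w)/w$ has all absolute values $1$, so it is a root of unity. Thus $w^\ell\in K$ and $\qq\in J$. So primes outside $J$ are useful. If $J$ contains no prime which splits completely over $\Q$, the claim follows from Theorem \ref{chebotarev}.

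Otherwise let $\qq\in J$ split completely, with $\qq^{\ell\theta}=(a)$. For each complex conjugation $\iota\in\Gal(K/\Q)$ we have $(a\,\iota(a))^d=\Nm(a)^2$. Hence $\theta+\iota\theta=k\sum_\sigma\sigma$, and $k$ is independent of $\iota$ by summing coefficients. So all absolute values of $y^\theta$ agree for every $y\in K^\times$, and $J$ contains the principal ideals. If $J$ misses an ideal class, the claim follows from Theorem \ref{chebotarev} for the Hilbert class field.

Suppose finally that $J$ contains all ideals. The generator $a$ is unique up to a root of unity, so $\psi(\af):=a^\ell$ is a $K$-valued algebraic Hecke character of conductor $1$. Let $\psi_2$ be its $2$-adic realization. If $(w)=\qq^\theta$, then $w^{\ell^2}=\psi(\qq)$. Consider
$$F:=F_{\mathrm{gen}}\cdot\prod_{\nu\in\NN_2}\big(\nu^{\ell^2}-\psi_2\big),$$
a virtual character of $G_2\times\mathbb{G}_m$. Let $H$ be the identity component of the Zariski closure of the Galois image in this product. It surjects onto $G_2$, so $F_{\mathrm{gen}}\neq0$ on $H$. It contains $G_2^{\mathrm{der}}\times1$, where the second factor is nonzero because no $\nu\in\NN_2$ is $W$-invariant. As $H$ is irreducible, $F\ne0$ on $H$. By Lemma \ref{generic}, primes $\qq\nmid\Delta$ with $F(\Frob_\qq)\ne0$ are useful. Lemma \ref{faltings} and Theorem \ref{chebotarev} now prove the claim.

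For each useful $\qq$, Minkowski's theorem gives a nonzero $y_\qq\in\qq$ with all conjugates $\ll(\Delta^{1/2}\Nm\qq)^{1/d}$. Then $(y_\qq)=\qq\af_\qq$ with $\Nm\af_\qq\ll\Delta^{1/2}$. The pair $(\af_\qq,\;y_\qq\bmod n\af_\qq)$ takes a small number of values, independently of $X$. So for a suitable small $X$ it takes the same value at two useful primes $\qq,\qq'\nmid n$ of distinct residue characteristics. Take $x:=y_\qq/y_{\qq'}$. If $x^\theta w'=w$, then comparing valuations above the residue characteristic of $\qq$ gives $(w)=\qq^\theta$, which is false.
\end{proof}

\subsection{A set of primes which detects almost every field.}

\begin{lem}\label{average}
Let $n_0$ be bounded and $n$ small. Then: there are an admissible extension $K_1/K$ and a set $\PP$ of at least $42d$ generic primes $\qq\nmid n\Delta$ of small norm with the following property. If $L/K$ is Galois of degree at most $n_0$, unramified outside $n$, and not contained in $K_1$, then at least a sixth of $\PP$ fails to split completely in $L$.
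\end{lem}

\begin{proof}
Lemma \ref{faltings} applied to $F_{\mathrm{gen}}$ gives a field $K_0$ and a class $C$. Let $\PP$ consist of the primes $\qq\nmid n\Delta$ of class $C$ and norm at most $\Delta^c$, with $c$ bounded and large. Call a field $L$ of the given degree and ramification exceptional if more than five sixths of $\PP$ splits completely in it.

Suppose $K_0\subsetneq K_0L_1\subsetneq K_0L_1L_2\subsetneq K_0L_1L_2L_3$ with all $L_i$ exceptional. Then more than half of $\PP$ splits completely in $L_1L_2L_3$. But each element of $C$ has at least $8$ lifts to $\Gal(K_0L_1L_2L_3/K)$. At most one lift is trivial on $L_1L_2L_3$, and that lift shares its coset in Theorem \ref{chebotarev} with at least three others. So at most a third of $\PP$ splits completely, up to $O(\log\Delta)$ primes. This is a contradiction. Hence $K_0$ and at most two exceptional fields generate a field $K_1$ containing all exceptional fields.
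\end{proof}

\section{Proof of Theorem \ref{parabolic}.}

\begin{proof}[Proof of Theorem \ref{parabolic}]
We may assume that $K$ is prepared. Since $\OO$ is strictly henselian, $\GG$ and its parabolic subgroup $P$ come from split groups over $\Z$. Write $P=P(\lambda)$ for a nontrivial cocharacter $\lambda$ of $\GG^{\mathrm{der}}$, and let $\Lambda\subseteq V$ be a $\GG$-stable lattice. The group $P$ acts on the quotient of $\Lambda$ of lowest $\lambda$-weight. Let $r$ be the rank of this quotient and $\nu$ its determinant. The $\lambda$-weights of $V$ sum to zero and do not all vanish, so $\langle\nu,\lambda\rangle<0$. Thus $\nu\in\NN_p$. Composition with $\nu$ gives a character $\chi:\Gal(\Qbar/K)\to(\OO/p^m)^\times$.

The coefficients of $\prod_{w\in W}(t-w\nu)$ are integer combinations of characters of Weyl modules, so they are regular functions on $\GG$. On $P$ this polynomial vanishes at $t=\nu$, as one checks on the generic fibre. Therefore
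\begin{equation}\label{values}
\chi(\gamma)\text{ is congruent modulo }p^{m/|W|}\text{ to an element of }\NN_p(\gamma)
\end{equation}
for every $\gamma\in\Gamma$.

Let $E$ be the compositum of all extensions of $\Q_p$ of degree at most $\max(2g,d)$. Its degree is bounded. By \eqref{values}, $\chi\bmod p^{m/|W|}$ takes values in $(\oo_E/p^{m'})^\times$, where $m'$ is the least element of $v(E^\times)$ with $m'\ge m/|W|$. We now write $\chi$ for this character. It is unramified outside $p$ by \eqref{values}, since inertia there acts unipotently.

The lattice $\Lambda$ and its quotient descend to $\oo_{E'}$ for some finite $E'/E$. As a $\Z_p$-module, the descended lattice is $T_pA'$ for an $A'$ isogenous to a power of $A$. Taking determinants gives a surjection $(T_pA')^{\otimes r}\to(\oo_{E'}/p^{m/|W|})(\chi)$. The target is a faithful $\oo_E/p^{m'}$-module, so it surjects onto $(\oo_E/p^{m'})(\chi)$. Thus Lemma \ref{local} applies at every place above $p$.

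Given $\theta$ and $n$, take $\qq,\qq',x$ from Lemma \ref{pair}. Form the product of all nonzero numbers $x^\theta w'-w$, where $w$ and $w'$ are products of at most $2g$ Frobenius eigenvalues at $\qq$ and $\qq'$ respectively. This product lies in $K$. Let $Z(\theta,n)$ be $\Nm(\qq\qq')$ times the absolute value of the numerator of its norm. Let $Z(n)$ be the product of the $Z(\theta,n)$ over all $\theta$ whose coefficients obey the bound in Lemma \ref{local}. It is a small positive integer \emph{which does not depend on $p$}.

First we show that $p\mid Z(1)$. Lemma \ref{local}(1) and global reciprocity give a $\theta$ such that $\chi((y))\equiv y^\theta$ modulo the maximal ideal for all $y\in K^\times$ prime to $p$. Take the data attached to $(\theta,1)$. If $p\nmid\Nm(\qq\qq')$, then \eqref{values} gives $w\in\NN_p(\Frob_\qq)$ and $w'\in\NN_p(\Frob_{\qq'})$ with $v(x^\theta w'-w)>0$. This number is nonzero by Lemma \ref{pair}, and all factors in our product are integral above $p$. So $p\mid Z(1)$ in either case.

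Now let $c$ be as in Lemma \ref{local}, and suppose $m'\ge c$. Lemma \ref{local}(2) gives a $\theta'$ with $\chi((y))\equiv y^{\theta'}\pmod{p^{m'/c}}$ whenever $y\equiv1\pmod{p^c}$. Take the data attached to $(\theta',Z(1)^c)$. Then $\qq,\qq'\nmid p$ and $x\equiv1\pmod{p^c}$, and the same argument gives $m'/c\le v(Z(Z(1)^c))$.

In all cases $m\ll v\big(Z(1)\cdot Z(Z(1)^c)\big)$. A bounded power of this integer serves as $M$.
\end{proof}

\section{Two ``large image'' propositions.}\label{large}

Let $K$ be prepared. We first fix the quantities in which losses are measured.

Choose two generic primes of small norm and distinct residue characteristics. Given $p$, let $\pi\in\Gamma$ be a Frobenius element at one of them not above $p$, and let $\TT$ be the maximal torus it generates. There is a small integer, independent of $p$ and divisible by $(4g)!$, whose valuation $\eps=\eps_p$ satisfies $v(\xi(\pi)-1)\le\eps$ for all nontrivial $\xi=\sum e_i\omega_i$ with $|e_i|\le4$. Lagrange interpolation gives the following.
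\begin{itemize}
\item[$(*)$] The projectors onto the weight spaces of $\TT$ in $V$ lie in $p^{-O(\eps)}\OO[\pi]$. Those in $\End(V)$ lie in $p^{-O(\eps)}\OO[\mathrm{Ad}\,\pi]$.
\end{itemize}

Apply Lemma \ref{average} with $n_0=(2^{2g})!$ and $n=c_1!\,\Delta$, where $c_1:=2^{2g+3}gd$. Let $M$ be the integer of Theorem \ref{parabolic} for $A/K_1$. It also serves for $A/K$.

For $\qq\in\PP$, consider the numbers $z-\zeta$, where $z$ is a product of at most $4g$ Frobenius eigenvalues at $\qq$ and their inverses, and $\zeta\ne1$ is a root of unity of order at most $2^{2g}$. They are nonzero because $\qq$ is generic. Let $n_\qq$ be the absolute value of the numerator of their product. Put
$$b_p:=\eps_p+v_p(M)+\frac1{|\PP|}\sum_{\qq\in\PP}v_p(n_\qq).$$
All the integers involved are small, so
\begin{equation}\label{budget}
\sum_pb_p\log p\ll\log\Delta.
\end{equation}

Fix $p$ and, by Lemma \ref{models}(1), a model $\GG$ with $\Gamma\subseteq\GG(\OO)$. Fix a Chevalley system of root vectors of $\GG$. (Its torus need not be $\TT$.) Write $V=\bigoplus V_i^{\oplus m_i}$ with the $V_i$ irreducible and distinct. Let $\Lambda_i\subseteq V_i$ be a Weyl module, and put $\Lambda_0:=\bigoplus\Lambda_i^{\oplus m_i}$.

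Let $A'$ be $K$-isogenous to $A$. Using any $K$-isogeny, regard $\Lambda:=T_pA'\otimes\OO$ as a lattice in $V$. Put $\LL:=\Lie G^{\mathrm{der}}\cap\End(\Lambda)$, which is stable under conjugation by $\Gamma$.

\subsection{Types $\mathsf{B}$, $\mathsf{C}$, and $\mathsf{D}$.}

\begin{prop}\label{nonA}
Let $Y$ be a Chevalley root vector lying in $\sfr_p\otimes\Qbar_p$. Then: $p^{O(b_p)}\delta(A')\,Y\in\LL$.
\end{prop}

\begin{proof}
We first show that $p^{O(b_p)}\LL$ preserves $\Lambda_0$. By $(*)$ it suffices to treat $\TT$-eigenvectors in $\LL$. An element of $\LL\cap\Lie\TT$ acts by an integral scalar on each weight space of $V$. So it lies in $p^{-O(\eps)}\OO[\pi]$, and $\pi$ preserves $\Lambda_0$.

For each root $\alpha$ of $\TT$, let $X_\alpha$ generate the intersection of $\LL$ with the root space. By Theorem \ref{monodromy}(3) we have $X_\alpha^2=0$. So $1+X_\alpha=\exp X_\alpha$ lies in $G\cap\GL(\Lambda)$. These finitely many elements and $\Gamma$ lie in a compact group defined over a finite extension of $\Q_p$, hence in some $h\GG(\OO)h^{-1}$. So each $X_\alpha$ preserves $h\Lambda_0$.

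Now $\Gamma\subseteq\GG(\OO)\cap h\GG(\OO)h^{-1}$. By Lemma \ref{models}(2) and Theorem \ref{parabolic}, $h\in\GG(\OO)\,t\,\GG(\OO)$ with $|v(\beta(t))|\le v(M)$ for all simple roots $\beta$. So on each $V_i$ the eigenvalues of $t$ have valuations within $O(b_p)$ of one another. Therefore $p^{O(b_p)}X_\alpha$ preserves $\Lambda_0$, as claimed.

Since $Y$ also preserves $\Lambda_0$, we get $\tr(Y\LL)\subseteq p^{-O(b_p)}\OO$. So $p^{O(b_p)}Y\in L_p(A')^\vee\otimes\OO$, and $\delta(A')$ multiplies this lattice into $\LL$.
\end{proof}

\subsection{Type $\mathsf{A}$.}

\begin{prop}\label{typeA}
Let $Y$ be a Chevalley root vector lying in a simple ideal $\mathfrak{sl}_n$ of $\Lie G$. Then: $p^{O(b_p)}Y\in\LL$.
\end{prop}

\begin{proof}
Note that $n\le2g$. Using $\GG\to\mathrm{PGL}_n$, lift each $\gamma\in\Gamma$ to $\GL_n(\OO)$. Choose an eigenbasis $e_1,\dots,e_n$ for $\pi$ consisting of primitive vectors. Its span contains $p^{O(\eps)}\OO^n$. In this basis, the entries of $Y$ and of every $\gamma$ have valuation at least $-O(\eps)$, and $\det\gamma$ is a unit. Let $E_{ij}$ be the matrix units. The element $E_{ii}-1/n\in\Lie\TT$ has eigenvalues in $\frac1n\Z$ on $V$, so $p^{O(\eps)}(E_{ii}-1/n)\in\LL$ by $(*)$.

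For $i\ne j$ let $f(i,j)$ be the least $t$ with $p^tE_{ij}\in\LL$, and put $f(i,i)=0$. Taking brackets gives $f(i,k)\le f(i,j)+f(j,k)$ for $i\ne k$. We must show that $\mu:=\max f\ll b_p$. So assume $\mu>C\eps$, with $C$ bounded and large. By pigeonhole there is an $a$ with $\mu\ll a\le\mu/10$ such that $f$ takes no value in $(a,10a]$. We take $C$ so large that every term $O(\eps)$ below is at most $a$.

\emph{Step 1: a permutation action.} Write $i\to j$ if $f(i,j)\le a$. This relation is reflexive and transitive, and it does not hold for all pairs. Call $X\subseteq\{1,\dots,n\}$ \emph{closed} if $i\to j$ and $j\in X$ imply $i\in X$. There is a proper nonempty closed set.

Let $i\to j$ and $k\not\to l$. Conjugate $E_{ij}$ (or $E_{ii}-1/n$ if $i=j$) by $\gamma$, and project onto the root space of $E_{kl}$ using $(*)$. This gives
\begin{equation}\label{entries}
v(\gamma_{ki})+v\big((\gamma^{-1})_{jl}\big)\ge8a.
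\end{equation}
For $X$ closed, put
\begin{align*}
X'&:=\{k: v(\gamma_{ki})<4a\text{ for some }i\in X\},\\
X''&:=\{l: v((\gamma^{-1})_{jl})\ge4a\text{ for all }j\notin X\}.
\end{align*}
Since $\det\gamma$ is a unit, $|X'|\ge|X|\ge|X''|$. If $l\to k$ and $k\in X'$, then \eqref{entries} for $\gamma^{-1}$ shows that $l\in X''$. So $X'=X''$, and this set is closed and of size $|X|$. Call it $\gamma X$.

Modulo $p^{3a}$, the columns of $\gamma'\gamma$ indexed by $X$ are supported both on $\gamma'(\gamma X)$ and on $(\gamma'\gamma)X$. The determinant forces these sets to agree. So $\Gamma$ acts continuously on the closed sets. Let $L/K$ be the Galois extension cut out by this action. Its degree is at most $n_0$.

\emph{Step 2: elements acting nontrivially.} Suppose $X$ lies in a $\gamma$-orbit of length $t>1$. Modulo $p^{3a}$, the matrix of $\bigwedge^{|X|}\gamma$ is block triangular, with a cyclic block indexed by this orbit. So its characteristic polynomial is congruent modulo $p^{2a}$ to a monic polynomial with a factor $T^t-u$. All roots of that polynomial are units. Each root of $T^t-u$ is congruent modulo $p^{2a/2^n}$ to an eigenvalue of $\bigwedge^{|X|}\gamma$.

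Ratios of eigenvalues of the $n\times n$ matrix $\gamma$ are eigenvalues of $\mathrm{Ad}\,\gamma$ on $\End(V)$. Hence there is a product $z$ of at most $4g$ eigenvalues of $\gamma^{\pm1}$ on $V$ with
\begin{equation}\label{rootofunity}
v(z-\zeta_t)\gg a,
\end{equation}
where $\zeta_t$ has exact order $t\le2^{2g}$.

\emph{Step 3: $L$ is unramified outside $c_1!\,\Delta$.} We need only consider places above $p$ when $p>c_1$. Wild inertia then acts trivially. Suppose a lift $\gamma$ of a topological generator of tame inertia acts nontrivially. By \eqref{rootofunity} and Section \ref{local facts}, some tame character of amplitude at most $4gd$ has exact order $t$. Since $4gdt<p-1$, the exponents of its $t$-th power all vanish. So the character is trivial, a contradiction.

\emph{Step 4.} Suppose $L\subseteq K_1$. Then $\Gal(\Qbar/K_1)$ preserves, modulo $p^{3a}$, the direct summand of $\OO^n$ determined by a proper nonempty closed set. Theorem \ref{parabolic} gives $3a\le v(M)$.

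Suppose instead $L\not\subseteq K_1$. By Lemma \ref{average}, at least a seventh of the $\qq\in\PP$ are prime to $p$ and have Frobenius acting nontrivially. For these, \eqref{rootofunity} gives $a\ll v(n_\qq)$. In both cases $\mu\ll a\ll b_p$.
\end{proof}

\section{Proof of Theorem \ref{main}.}

\subsection{From maximal orders to discriminants.}

\begin{lem}\label{disc}
Let $C/K$ be an abelian variety of dimension at most $2g$. Write the $\Qbar_p$-algebra spanned by Galois on $V_pC\otimes\Qbar_p$ as $\prod\End(V_i)$. Let $\Lambda_i\subseteq V_i$ be lattices, and put $R_0:=\prod\End(\Lambda_i)$. Suppose $p^\beta R_0$ preserves $\Lambda:=T_pC\otimes\OO$. Then: $v(\disc C)\ll\beta+v((4g)!)$.
\end{lem}

\begin{proof}
We have $\Lambda\subseteq R_0\Lambda\subseteq p^{-\beta}\Lambda$. By Morita equivalence $R_0\Lambda=\bigoplus\Lambda_i\otimes M_i$ with the $M_i$ free. The commutant of $R_0$ on this lattice is $\prod\End(M_i)$, whose discriminant divides a bounded power of $\prod\dim V_i$. By Theorem \ref{monodromy}(1), $\End_K(C)\otimes\OO$ contains $p^\beta\prod\End(M_i)$.
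\end{proof}

\subsection{From discriminants to isogenies.}

Statements of the following kind are due to Masser--W\"ustholz \cite{MW95} and R\'emond \cite{Rem}. We prove the form we need.

\begin{lem}\label{isogenies}
Let $A,B/K$ be $K$-isogenous of dimension $g$, and put $D:=2\disc(A\times B)$. Then: isogenies of degree at most $D^{O(1)}$ generate $\Hom_K(A,B)$.
\end{lem}

\begin{proof}
Everything here is over $K$. Recall that an isogeny of degree $n$ yields one of degree $n^{2g-1}$ in the other direction.

A maximal order containing $\End(A\times B)$ does so with index at most $D$. Multiplying the Tate modules by it gives isogenies $A\to A'$ and $B\to B'$ of degree at most $D^{2g}$, with $\End(A'\times B')$ maximal and of discriminant at most $D$. Maximal orders are hereditary. So the saturated right ideal of endomorphisms with image in a given abelian subvariety is generated by an idempotent. Hence $A'$ and $B'$ are products of simple abelian varieties. The trace form splits accordingly into the pairings between the groups $\Hom(C,C')$ and $\Hom(C',C)$, for simple factors $C,C'$. Each pairing has determinant at most $D$.

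Let $C,C'$ be isogenous simple factors. By a quasi-isogeny, view $\Hom(C,C')$ and $\Hom(C',C)$ as lattices in $\End(C)\otimes\mathbb{R}$, with a Rosati norm $|\cdot|$. The product of their covolumes is at most $D$. So there are nonzero $x:C\to C'$ and $y:C'\to C$ with $|x||y|\ll D$, and then $\deg x\le\deg(yx)\le D^{O(1)}$.

We thus obtain isogenies $\alpha:C_0\to A$ and $\beta:B\to C_0$ of degree at most $D^{O(1)}$, where $C_0=\prod C_i^{n_i}$ and the $C_i$ are simple, pairwise nonisogenous, and have $\disc C_i\le D$. Nonzero elements of $\End(C_i)$ have degree at least $1$, hence norm $\gg1$. By Minkowski's second theorem, $\End(C_0)=\prod M_{n_i}(\End C_i)$ has a basis of elements of norm at most $D^{O(1)}$.

The map $\varphi\mapsto\beta\varphi\alpha$ does not decrease degrees. It identifies $\Hom(A,B)$ with a lattice between $n\End(C_0)$ and $\End(C_0)$, where $n=\deg\alpha\deg\beta$. This lattice has generators $h_j$ of norm at most $D^{O(1)}$. As $\deg(h_j+t)$ is monic of degree $2g$ in $t$, some $h_j+k_jn$ with $0\le k_j\le2g$ is an isogeny. These isogenies and $n$ generate the lattice.
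\end{proof}

\subsection{Proof of Theorem \ref{main}.}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{isogenies} it suffices to bound $\disc(A\times B)$. Let $K'/K$ be admissible and prepared, and let $R\subseteq R'$ be the endomorphism rings of $A\times B$ over $K$ and $K'$. Averaging over $\Gal(K'/K)$ gives $[K':K]R^\vee\subseteq R'^\vee$. Hence $[K':K]\disc(R')$ kills $R^\vee/R$. So we may assume that $K$ is prepared.

Use the notation of Section \ref{large}, and put $R_0=\prod\End(\Lambda_i)$. Each $\Lambda_i$ has a basis $(e_\omega)$ indexed by one Weyl orbit. A Chevalley root vector $Y_\alpha$ sends $e_\omega$ to $\pm e_{\omega+\alpha}$ if $\langle\omega,\alpha^\vee\rangle=-1$, and to $0$ otherwise. The projectors $\pm Y_\alpha Y_{-\alpha}$ separate the weights in an orbit, and the $Y_\alpha$ connect them. So each matrix unit of $\End(\Lambda_i)$ is the projector onto the $V_i$-isotypic component times an integral polynomial of bounded degree in the $Y_\alpha$.

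Distinct $V_i$ have disjoint sets of weights, so the isotypic projectors lie in $p^{-O(\eps)}\OO[\pi]$. Now apply Propositions \ref{nonA} and \ref{typeA} to both $A$ and $B$. We find that $p^\beta R_0$ preserves $T_p(A\times B)\otimes\OO$ for some $\beta\ll b_p+v(\delta(A)\delta(B))$. By Lemma \ref{disc},
$$v_p(\disc(A\times B))\ll b_p+v_p(\delta(A)\delta(B)).$$
Multiply by $\log p$, sum over $p$, and use \eqref{budget}.
\end{proof}

\section{Proof of Theorem \ref{overQ}.}

In this section ``computable'' means computable from $g$ and $S$. We use the following.

\begin{thm}\label{modularity}\leavevmode
\begin{enumerate}
\item (Khare--Wintenberger \cite{KW}.) Let $p\ge5$, and let $\bar r:\Gal(\Qbar/\Q)\to\GL_2(\overline{\mathbb{F}}_p)$ be irreducible, finite flat at $p$, and of cyclotomic determinant. Then: $\bar r$ arises from a weight two newform whose level is its prime-to-$p$ conductor.
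\item (\cite[Theorem 1.0.4]{Pan} for $p\ge5$, \cite[Theorem 1.0.2]{Zha} for $p=3$, \cite{OAI} for $p=2$, completing work of Skinner--Wiles, Kisin, Emerton, and others.) Let $r:\Gal(\Qbar/\Q)\to\GL_2(\Qbar_p)$ be continuous, irreducible, odd, finitely ramified, and de Rham at $p$ with distinct Hodge--Tate weights. Then: up to twist, $r$ arises from a cuspidal eigenform.
\end{enumerate}
\end{thm}

Call an abelian variety \emph{typical} if it has dimension $2$ or $3$ and geometric endomorphism ring $\Z$. By Serre \cite{SerIV}, its monodromy groups are the full groups $\GSp$.

\begin{lem}\label{classification}
Let $\dim A\le3$ and suppose some $\sfr_p\ne0$. Then: $A$ has a typical abelian subvariety $A_1$ defined over $K$, and $\sfr_p=\mathfrak{sp}(V_pA_1)$ for all $p$.
\end{lem}

\begin{proof}
A simple Lie algebra not of type $\mathsf{A}$ has no nontrivial representation of dimension less than $4$. So $V$ has a $G$-constituent of dimension at least $4$. It is unique and has multiplicity one, since $\dim V\le6$. By Theorem \ref{monodromy}(1), the corresponding simple factor of $\End(A_{\Qbar})\otimes\Q$ is $\Q$. It cuts out $A_1$, which is defined over $K$ by uniqueness. The complement has dimension at most $1$.
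\end{proof}

\begin{prop}\label{typical}
There is a computable $c\in\Z^+$ such that, for every typical $A/\Q$ with good reduction outside $S$ and every $p$, we have $\OO[\Gamma_p]\supseteq c\End(\Lambda_0)$ for some lattice $\Lambda_0\subseteq V$.
\end{prop}

The proof occupies the next three subsections.

\subsection{A summand of rank two.}

Let $A/\Q$ be typical. Take $\pi$, $\eps$, and $M$ as in Section \ref{large}, over an admissible prepared field. Let $E$ be the compositum of the extensions of $\Q_p$ of degree at most $6$.

Fix a polarization form on $V_pA$, and let $\Lambda$ be maximal among the $\Gamma$-stable $\Z_p$-lattices on which it is integral. Then $p\Lambda^\vee\subseteq\Lambda$. So $\Lambda_0:=\Lambda\otimes\oo_E+\sqrt p\,\Lambda^\vee\otimes\oo_E$ is self-dual and $\Gamma$-stable, and $\GSp(\Lambda_0)$ gives a model. Choose primitive eigenvectors $e_{\pm1},\dots,e_{\pm\dim A}\in\Lambda_0$ of $\pi$, indexed so that $e_i$ pairs only with $e_{-i}$.

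Let $f(i,j)$ be the least valuation of an $(i,j)$ entry of an element of $R:=\oo_E[\Gamma]$. It is finite, as $V$ is irreducible. Put $\mu_p:=\max(0,\max f)$. By $(*)$, $p^{f(i,j)+O(\eps)}E_{ij}\in R$ and $f(i,k)\le f(i,j)+f(j,k)+O(\eps)$. Thus $R\supseteq p^{\mu_p+O(\eps)}\End(\Lambda_0)$. It remains to show that $\mu_p=0$ for all $p$ beyond a computable bound, and to bound each remaining $\mu_p$.

Suppose $\mu_p>C(\eps+v(M))$, with $C$ bounded and large. As in Proposition \ref{typeA}, choose $a$ with $\mu_p\ll a\le\mu_p/10$ such that $f$ avoids $(a,10a]$, and take a proper nonempty closed set $X$. The direct summand $\Lambda_X\subseteq\Lambda_0$ determined by $X$ is $\Gamma$-stable modulo $p^{9a}$. So is its orthogonal $\Lambda_{X'}$, where $X'$ is the complement of $-X$. Hence the isotropic summand $\Lambda_{X\cap X'}$ is stable modulo $p^{7a}$.

By Theorem \ref{parabolic}, $X\cap X'$ is empty, that is, $X=-X$. So $|X|$ and $|X'|$ are even and positive, with sum $4$ or $6$. Exchanging them if necessary, we have $|X|=2$. The form on $\Lambda_X$ has valuation $O(\eps)$, so the determinant of the action on $\Lambda_X$ is cyclotomic modulo $p^{6a}$. We obtain a subrepresentation
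\begin{equation}\label{ranktwo}
r_A:\Gal(\Qbar/\Q)\to\GL_2(\oo_E/p^m),\qquad m\gg\mu_p,\qquad\det r_A=\cyc,
\end{equation}
of $\Lambda_0/p^m$. Its characteristic polynomials divide those of $A$.

By a \emph{modular system} we mean the compatible system of a weight two newform, or $\psi\oplus\psi^{-1}\cyc$ with $\psi$ a Dirichlet character. We denote Frobenius polynomials by $P_{f,q}$ and $P_{A,q}$.

\begin{lem}\label{separate}
From $S$ and a finite set $\FF$ of modular systems one can compute $B(\FF)$ with the following property. For every typical $A/\Q$ with good reduction outside $S$ and every $f\in\FF$, there are two primes $q\le B(\FF)$, outside $S$ and the level of $f$, at which the resultant of $P_{A,q}$ and $P_{f,q}$ is nonzero and has absolute norm at most $B(\FF)$.
\end{lem}

\begin{proof}
The Zariski closure of the $2$-adic Galois image in $\GSp\times\GL_2$ surjects onto $\GSp$. Since $\Sp$ is almost simple of dimension greater than $4$, the closure contains $\Sp\times1$. There the resultant is $\det(\gamma-1)^2$, which is not identically zero. Apply Lemma \ref{faltings} and Theorem \ref{chebotarev}, with constants now depending on $f$, and then the Weil bounds.
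\end{proof}

\subsection{Large primes.}

Let $p\ge5$ lie outside $S$ and be so large that $\eps=v(M)=0$. Suppose $\mu_p>0$, and let $\bar r$ be the residual representation of \eqref{ranktwo}. It is absolutely irreducible by Theorem \ref{parabolic}, because lines are isotropic. It is finite flat at $p$. Its prime-to-$p$ conductor divides the conductor of $A$, which is computably bounded \cite{BK}. By Theorem \ref{modularity}(1), $\bar r$ arises from a member $f$ of a computable finite set $\FF$ of newforms, independent of $p$. So $P_{f,q}$ divides $P_{A,q}$ modulo a prime above $p$, for every good $q\ne p$. Lemma \ref{separate} gives $p\le B(\FF)$.

\subsection{Small primes.}\label{smallprimes}

Now fix $p$. Let $L$ be the compositum of the extensions of $\Q_p$ of degree at most $|\GL_6(\Z/15)|$. Every $A$ under consideration is semistable over $L$. For $n\in\Z^+$, let $\Sigma_n$ be the set of continuous $r:\Gal(\Qbar/\Q)\to\GL_2(\oo_E/p^n)$ such that:
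\begin{itemize}
\item $r$ is unramified outside $S\cup\{p\}$ and has cyclotomic determinant;
\item over $L$, there is a stable $\oo_E$-submodule $U_n$ which prolongs to a finite flat group scheme over $\oo_L$ and has unramified quotient.
\end{itemize}
The second condition passes to submodules and quotients. So the $\Sigma_n$ form an inverse system, and $r_A\bmod p^n\in\Sigma_n$ for $n\le m$ by Section \ref{local facts}. Each $\Sigma_n$ is finite and can be listed. Indeed Hermite--Minkowski lists the representations, and finite flatness is tested by searching among finitely many orders for a Hopf order, as in \cite[\S5.2]{Alp}.

We claim that every $r\in\varprojlim\Sigma_n$ has the same characteristic polynomials as a member of a finite set $\FF_p$ of modular systems, computable from $S$ and $p$.

By K\"onig's lemma we may choose the $U_n$ so that each surjects onto the previous one. Their limit $U\subseteq\oo_E^2$ has unramified quotient. Each $U/p^k$ is a quotient of some $U_n$, hence finite flat. So $U$ is the Tate module of a $p$-divisible group \cite[Proposition 2.3.1]{Ray74}. As $\cyc$ is ramified, $U\ne0$. If $U$ has rank $2$, then $r$ is crystalline over $L$. If $U$ has rank $1$, then over $L$ the representation $r\otimes E$ is an extension of an unramified character by an unramified twist of $\cyc$, hence semistable. In both cases $r$ is odd and de Rham, with the Hodge--Tate weights of $1\oplus\cyc$.

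If $r$ is reducible over $\Qbar_p$, its semisimplification is $\psi\oplus\psi^{-1}\cyc$. Here $\psi$ is unramified outside $S\cup\{p\}$ and takes values in the roots of unity of $E$, and we can list all such $\psi$. Otherwise $r$ comes from a weight two newform, by Theorem \ref{modularity}(2). We bound its level by local-global compatibility (due to Carayol away from $p$ and to Saito \cite{Sai} at $p$). Away from $p$, the image of wild inertia injects into $\GL_2$ of the residue field of $E$. At $p$, inertia acts on the Weil--Deligne representation through $\Gal(L/\Q_p)$. Each gives a computable bound on the conductor exponent. This proves the claim.

Choose $k\in\Z^+$ with $p^k>B(\FF_p)$. By the claim and compactness, there is an $n\ge k$ with the following property. For each $r\in\Sigma_n$ there is an $f\in\FF_p$ such that $r(\Frob_q)$ has characteristic polynomial $P_{f,q}$ modulo $p^k$, for all primes $q\le B(\FF_p)$ outside $S\cup\{p\}$. This property is decidable, so we find such an $n$ by trying $n=k,k+1,\dots$ in turn.

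If \eqref{ranktwo} had $m\ge n$, then $p^k$ would divide one of the nonzero resultants in Lemma \ref{separate}, which is impossible. So $\mu_p\ll n+\eps+v(M)$. This proves Proposition \ref{typical}. \qed

\subsection{Proof of Theorem \ref{overQ}.}

\begin{proof}[Proof of Theorem \ref{overQ}]
Let $A_1,\dots,A_s$ represent the $\Q$-isogeny classes of typical simple factors of $A$. Let $e_1,\dots,e_s$ be the corresponding central idempotents of $\End_\Q(A\times B)\otimes\Q$, and put $e_0=1-\sum e_j$.

Fix $j\ge1$, and let $A'$ be a simple factor not $\Q$-isogenous to $A_j$. We claim that the resultant of the $2$-adic characteristic polynomials of $A_j$ and $A'$ is not identically zero on $\Gal(\Qbar/\Q)$. Otherwise the two representations share a weight, and by Theorem \ref{monodromy}(3) they share a geometric constituent. By Lemma \ref{classification}, $A'$ is then typical and geometrically isogenous to $A_j$. So it is $\Q$-isogenous to the twist of $A_j$ by a nontrivial quadratic character $\eta$. But the elements with $\eta=-1$ are Zariski dense in $\GSp$, and a general $\gamma\in\GSp$ shares no eigenvalue with $-\gamma$. This proves the claim.

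So the resultant is nonzero at two computably bounded good primes $q$. For each of them, some element of $\Z[\Frob_q]$ kills $T_pA'$ and acts on $T_pA_j$ as the resultant, for all $p\ne q$. Multiply these elements over the various $A'$. We find a computably bounded $c'\in\Z^+$ such that every $c'e_j$ preserves every $T_p(A\times B)$.

Thus $A\times B$ is isogenous, with computably bounded degree, to $\prod_{j=0}^sC_j$, where $C_j:=c'e_jA\times c'e_jB$. An isogeny changes $\disc$ by at most a bounded power of its degree, so it suffices to bound each $\disc C_j$. For $j\ge1$, use Proposition \ref{typical} and Lemma \ref{disc}. For $j=0$, both factors of $C_0$ have all $\sfr_p=0$ by Lemma \ref{classification}, so Theorem \ref{main} applies with $\delta=1$. We conclude by Lemma \ref{isogenies}.
\end{proof}

\section{Proof of Corollary \ref{count}.}

\begin{proof}[Proof of Corollary \ref{count}]
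Apply Lemma \ref{faltings} and Theorem \ref{chebotarev} to a difference of traces. It follows that an isogeny class is determined by its Frobenius traces at primes of small norm. So the number of classes is effectively bounded. Also, an abelian variety has at most $X^{O(1)}$ subgroups of order at most $X$. Hence (1) follows from Theorem \ref{main}, and (3) from Theorem \ref{overQ}.

For (2) it suffices to bound $\delta(A)$. We may assume that $A_1$ exists as in Lemma \ref{classification}. Let $\lambda$ be the polarization, $\langle\,,\rangle$ its form, and $U:=T_pA\cap V_pA_1$. By $(*)$, the orthogonal projector onto $V_pA_1$ has denominator $p^{O(\eps_p)}$ on $T_pA$. So the discriminant of $\langle\,,\rangle$ on $U$ has valuation $O(\eps_p+v(\deg\lambda))$.

The maps $x\mapsto\langle u,x\rangle u'+\langle u',x\rangle u$, for $u,u'\in U$, span a sublattice of finite index in $L_p$. Up to a bounded power of $2$, its discriminant is a bounded power of that of $U$. Therefore $\delta(A)\le(\Delta\cdot D)^{O(1)}$, and (1) applies.
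\end{proof}

\renewcommand{\refname}{References.}
\end{document}
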